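\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\pa}{\partial}

\begin{document}
\title{From involutes of a circle\\ to analytic embeddings of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gromov conjectured that the hyperbolic space $\HH^n$ has a proper real analytic isometric embedding into $\R^{2n}$. The case $n=2$ was recently proved by Guimar\~aes, and it yields such an embedding into $\R^{4n-4}$ for every $n$. By a theorem of Cartan at least $2n-1$ dimensions are needed.

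We prove the conjecture asymptotically: $\HH^n$ has a proper real analytic isometric embedding into a Euclidean space of dimension $2n+O(\sqrt n)$.

Most of the coordinates come from a product of plane curves, which are iterated involutes of circles with varying parameters. An identity of Ribaucour type shows that the rest of the metric splits into $O(\sqrt n)$ pieces of bounded dimension. The identity holds for arbitrary choices of certain functions of one variable, and this allows us to replace a smooth choice of these functions with an analytic one.
\end{abstract}

\section{Introduction}

The problem of realizing Lobachevsky's geometry on a submanifold of Euclidean space is as old as the first models of that geometry. Hilbert \cite{Hi} proved that the complete plane $\HH^2$ has no smooth isometric immersion into $\R^3$. Cartan \cite{Ca} showed that an open subset of $\HH^n$ can be isometrically immersed into $\R^N$ only if $N\ge 2n-1$. Moore \cite{Mo} conjectured that $N=2n-1$ is impossible for the whole space; he has proposed a proof in \cite{Mo2}, which we shall not need.

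The first global constructions are due to Blanu\v{s}a \cite{Bl}, who embedded $\HH^2$ into $\R^6$, and to Rozendorn \cite{Ro}, who immersed it into $\R^5$. Along the same lines Henke \cite{He} immersed $\HH^n$ into $\R^{4n-3}$, and Henke and Nettekoven \cite{HN} embedded it as a graph in $\R^{6n-6}$. Very recently Guimar\~aes \cite[Theorem B]{Gu} obtained a smooth isometric immersion into $\R^{2n}$. It is periodic along horospheres, hence neither injective nor proper. All these maps are glued from pieces or involve flat functions, and they are not real analytic.

Much less is known in the analytic category. The general theorem of Nash and Gromov recalled below gives a dimension which is quadratic in $n$. Gromov \cite{Gr17} conjectured that $2n$ dimensions suffice, even for a proper embedding.

\begin{defi}
We denote by $e(n)$ the least $N$ such that $\HH^n$ has a proper real analytic isometric embedding into $\R^N$.
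\end{defi}

Thus the conjecture says that $e(n)\le 2n$. Building on \cite{OAI}, Guimar\~aes \cite[Theorem A]{Gu} proved it for $n=2$. The hyperbolic metric is the sum of the $n-1$ metrics $\frac{1}{n-1}dt^2+e^{2t}dv_j^2$, each of which is a rescaled hyperbolic plane. So his theorem gives $e(n)\le 4n-4$, and as far as we know this was the best bound available. The aim of this paper is to prove (Theorem \ref{mainth}) that
\begin{equation}\label{result}
2n-1\le e(n)\le 2n+C\sqrt n
\end{equation}
for an absolute constant $C$. In particular $e(n)/n\to 2$, as the conjecture predicts. We do not prove the conjecture itself, and our constant $C$ is large, so that \eqref{result} improves on $4n-4$ only for large $n$.

Let us describe the difficulty. To accommodate the factor $e^{2t}$ one winds each horizontal direction around a small circle, and from time to time one has to increase the frequency of the winding. In \cite{Bl,Ro} this is done while the amplitude of the circle vanishes. The dimension count of \cite{Gu} comes from treating one direction at a time, so that all directions can share the same auxiliary coordinates. We use both ideas. However, sharing is harmless only because the waiting directions do not interact at all with the auxiliary coordinates, and an analytic interaction cannot be switched off.

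We therefore look for a class of maps in which all directions interact all the time, and the interaction can be computed exactly. We use plane curves with parallel tangents, that is, Combescure transforms of one another. Their interaction is governed by the bilinear potential familiar from the vectorial Ribaucour transformation of orthogonal nets and submanifolds \cite{LM,DFT}. The directions are arranged in about $\sqrt n$ rows and $\sqrt n$ columns, and each row and each column needs only a bounded number of auxiliary coordinates. The data of the construction are functions of one variable, subject only to strict inequalities.

Apart from the implicit function theorem, the construction uses two classical results.

\begin{theorem}[Nash \cite{Na} in the compact case; Gromov {\cite[\S 3.1.7]{Gr86}}]\label{NG}
Every connected real analytic Riemannian manifold $M$, compact or not, has a real analytic isometric embedding into a Euclidean space whose dimension $N(\dim M)$ depends only on $\dim M$.
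\end{theorem}

\begin{theorem}[Whitney {\cite[Lemma 6]{Wh}}]\label{Wh}
Given a smooth function $f$ and a positive continuous function $\epsilon$ on $\R$, there is a real analytic function $\tilde f$ with $|\tilde f^{(l)}-f^{(l)}|<\epsilon$ on $\R$ for $0\le l\le 3$.
\end{theorem}

\vspace{0.2in}
Here is the plan of the paper. Section 2 contains the basic identity for one curve. In Section 3 we couple the curves through a system of implicit equations, compute the induced metric, and list the inequalities that a solution should satisfy. In Section 4 we find smooth data for which they hold, and in Section 5 we make the data analytic. In Section 6 we assemble the embedding. Section 7 collects some open problems.

\section{The involutes of a circle}

Products of $1$-forms are always symmetric products, and a prime is a derivative in the variable $x$. To a real polynomial $h(x)$ we attach
\begin{equation}\label{defs}
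P[h]=h+h'',\qquad \Gamma[h]=e^{\ii x}(h''-\ii h'),\qquad I[h,x](f)=2\int_0^x f\,P[h]'.
\end{equation}
The last expression is a linear functional of the polynomial $f$. Since $\Gamma[h]'=P[h]'e^{\ii x}$, the plane curve $\Gamma[h]$ has tangent angle $x$ and signed arc length $P[h]$. For $h=c+rx$ it is a circle of radius $|r|$; in higher degree it is an iterated involute of a circle.

Let $\PP$ be the space of even polynomials of degree at most $42$. It has dimension $22$. If $p$ is a function with values in $\PP$ and $s$ is a function with values in $\PP^*$, we write $\langle dp,ds\rangle=\sum_l dp_l\,ds_l$, the components being taken in dual bases.

\begin{lemma}\label{basic}
Let $h=c+rx+p$ with $p\in\PP$. Regard $V=P[h](x)$, $\Gamma=\Gamma[h](x)$ and $I=I[h,x]$ as functions of $(c,r,p,x)$. Then
\begin{align}
dV^2-|d\Gamma|^2&=dc\;d(2V-c)+dr\;d\big(I(\mathrm{id})-r\big)+\langle dp,dI\rangle+Z(p),\label{id1}\\
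|\Gamma|^2&=r^2+p''(0)^2+I(p''),\label{id2}
\end{align}
where $\mathrm{id}$ is the polynomial $x$ and $Z(p)=\big(d(p(0)+p''(0))\big)^2-\big(dp''(0)\big)^2$.
\end{lemma}

\begin{proof}
Write $P=P[h]$. Let $f$ be a variation of $h$ and $dx$ a variation of $x$. Then
$$dV=P'dx+f''+f,\qquad d\Gamma=e^{\ii x}(P'dx+f''-\ii f').$$
Therefore $dV^2-|d\Gamma|^2=2fP'dx+G(x)$, where $G=(f+f'')^2-f''^2-f'^2$. Since $G'=2f(f+f'')'$, this equals
$$\Big[2fP'dx+2\int_0^x f\,P[f]'\Big]+G(0).$$
The bracket is the variation of the functional $I$, evaluated on $f$. Put $\varpi=p(0)+p''(0)$. Using $p'(0)=0$ we obtain
$$dV^2-|d\Gamma|^2=dc\;dI(1)+dr\;dI(\mathrm{id})+\langle dp,dI\rangle+(dc+d\varpi)^2-(dp''(0))^2-dr^2.$$
Substituting $I(1)=2(V-c-\varpi)$ gives \eqref{id1}. The function $|\Gamma|^2=h'^2+h''^2$ has derivative $2h''P'=2p''P'$ in $x$, which gives \eqref{id2}.
\end{proof}

\section{The implicit system}

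Fix $n\ge2$ and put
$$m=\lceil\sqrt n\,\rceil,\qquad k=\lceil n/m\rceil+2,\qquad K=k+m.$$
Choose $\nu\in\R^k$ with entries linearly independent over $\mathbb Q$. The real $k\times m$ matrices $v=(v_{ij})$ such that
\begin{equation}\label{columns}
\sum_i v_{ij}=0,\qquad \sum_i\nu_iv_{ij}=0\qquad(j=1,\dots,m)
\end{equation}
form a space of dimension at least $(k-2)m\ge n$. Let $W$ be an $n$-dimensional subspace of it, with the norm $|v|^2=\sum v_{ij}^2$. We work on
$$U=\{(\tau,v):\ \tau\ge-1,\ v\in W,\ |v|\le2\}.$$
The indices always run over $1\le i\le k$, $1\le j\le m$ and $0\le l\le 21$. Set
$$\delta_0=\frac1{1000K},\qquad\delta(\tau)=\delta_0e^{-2\tau},\qquad\Lambda(\tau)=\frac{10}{\delta(\tau)}.$$

\subsection{Data and solutions}

By \emph{data} we mean smooth real functions $c_j,r_j,X_j,\varepsilon,\kappa$ of $\tau$, together with a smooth curve $Q(\tau)\in\PP$. A dot denotes their derivative in $\tau$. Put $Q_l=\Lambda^l\,\pa_x^{2l}Q$. We call the data \emph{regular} if they are real analytic, $\varepsilon>0$, and $Q(\tau)$ has degree exactly $42$ for all $\tau$. In that case the $Q_l(\tau)$ form a basis of $\PP$.

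We introduce real unknowns $x_{ij}$, $y_{il}$, $w_j$ and the polynomials
$$p_i=\sum_l y_{il}Q_l,\qquad h^\circ_{ij}=c_j+r_jx+p_i,\qquad h_{ij}=h^\circ_{ij}+\varepsilon w_jx.$$
Define $s_i\in\PP^*$ and $b_j\in\R$ by
$$s_i=\sum_j\big(I[h_{ij},x_{ij}]-I[h^\circ_{ij},X_j]\big),\qquad
b_j=\sum_i\big(I[h_{ij},x_{ij}](\mathrm{id})-r_j-\varepsilon w_j\big).$$
The system we shall study is
\begin{equation}\label{system}
P[h_{ij}](x_{ij})=v_{ij},\qquad y_{il}=s_i(Q_l),\qquad w_j=\varepsilon b_j.
\end{equation}
It is polynomial in the unknowns and involves only the values of the data at $\tau$. By a \emph{solution} we mean a smooth solution on $U$ along which the Jacobian with respect to the unknowns is invertible. A solution defines a map
$$F:U\to\mathbb C^{km},\qquad F_{ij}=\Gamma[h_{ij}](x_{ij}).$$
For instance, if $Q=0$, $\varepsilon=0$ and $r_j>0$, then $F_{ij}$ winds the coordinate $v_{ij}$ around a circle of radius $r_j$.

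\subsection{The blocks}

A \emph{block} $\beta$ is either a row $i$ or a column $j$, so there are $K$ blocks. Its \emph{base} has coordinates $(\tau,y_{i0},\dots,y_{i,21})$ for a row and $(\tau,w_j)$ for a column. A solution gives a map $\pi_\beta$ from $U$ to each base. Vectors with $d\tau=0$ are called \emph{vertical}, and $d_y$ is the vertical part of the differential on a base. To each block we now attach a function $\sigma_\beta$ and a positive semidefinite form $T_\beta$.

For the column $j$ we put
$$\sigma_\beta=k\big((r_j+\varepsilon w_j)^2-r_j^2\big),\qquad T_\beta=dw_j^2.$$

For the row $i$, let $V^\circ_{ij}=P[h^\circ_{ij}](X_j)$ and $\Gamma^\circ_{ij}=\Gamma[h^\circ_{ij}](X_j)$. These are functions on the base, affine in $y_i$. Put
$$\sigma_\beta=\sum_j|\Gamma^\circ_{ij}|^2+\Lambda^{-1}\sum_{l\le20}y_{il}\,y_{i,l+1}.$$
With $\alpha_{il}=s_i(\dot Q_l)$, consider the form
\begin{equation}\label{Si}
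S_\beta=\sum_l\big(dy_{il}^2-2\alpha_{il}\,dy_{il}\,d\tau\big)-2\kappa y_{i0}\,dy_{i0}\,d\tau+\sum_j\big((dV^\circ_{ij})^2-|d\Gamma^\circ_{ij}|^2\big)
\end{equation}
on the tangent space of the base at $\pi_\beta(\tau,v)$. Its restriction $A$ to vertical vectors depends only on $\tau$. Suppose that $A$ is positive definite. For a tangent vector $\xi$ let $\zeta_\xi$ be the vertical part of $S_\beta(\xi,\cdot)$, and put
\begin{equation}\label{Ti}
T_\beta(\xi,\xi')=A^{-1}(\zeta_\xi,\zeta_{\xi'}).
\end{equation}
Then $T_\beta$ agrees with $S_\beta$ as soon as one argument is vertical. Hence $S_\beta-T_\beta$ is a multiple of $d\tau^2$.

Finally, we define the \emph{defect} of the solution to be the tensor on $U$
$$\Delta=|dv|^2-|dF|^2-\sum_\beta\pi_\beta^*T_\beta.$$

\begin{theorem}\label{split}
Consider a solution for regular data, with $A$ positive definite. Then each $T_\beta$ is an analytic tensor field on its base, and
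\begin{equation}\label{splitting}
|F|^2=\sum_\beta\sigma_\beta\circ\pi_\beta,\qquad \Delta=d\tau\,dE+q\,d\tau^2,\qquad q=\sum_\beta q_\beta\circ\pi_\beta.
\end{equation}
Here $E$ is analytic on $U$ with $E(\tau,0)=0$, and $q_\beta$ is an analytic function on the base of $\beta$.
\end{theorem}

\begin{proof}
The solution is analytic by the implicit function theorem. The $Q_l$ form a basis and $s_i(Q_l)=y_{il}$, so $s_i$ is an analytic function on the base of the row $i$. The same follows for $\alpha_{il}$, $S_\beta$ and $T_\beta$. Likewise $b_j=w_j/\varepsilon$ is an analytic function on the base of the column $j$.

Apply \eqref{id2} to $(h_{ij},x_{ij})$ and to $(h^\circ_{ij},X_j)$, subtract, and sum over $j$:
$$\sum_j\big(|F_{ij}|^2-|\Gamma^\circ_{ij}|^2\big)=\sum_j\big((r_j+\varepsilon w_j)^2-r_j^2\big)+s_i(p_i'').$$
We have $Q_l''=\Lambda^{-1}Q_{l+1}$ for $l\le 20$ and $Q_{21}''=0$. Thus $s_i(p_i'')=\Lambda^{-1}\sum_{l\le 20} y_{il}y_{i,l+1}$, and summing over $i$ gives the first formula.

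Let $\II$ be the vector space of tensors $d\tau\,dE+q\,d\tau^2$ with $E$ analytic and $q$ a sum of analytic functions on the bases. We write $\equiv$ for equality modulo $\II$. If $f(\tau)$ is analytic and $\varphi$ is an analytic function on a base, then
\begin{equation}\label{trivial}
f\,d\tau\,d\varphi=d\tau\,d(f\varphi)-\dot f\varphi\,d\tau^2\equiv0.
\end{equation}

Apply \eqref{id1} to $(h_{ij},x_{ij})$ and sum over $i$ and $j$. By the first condition in \eqref{columns}, the terms containing $dc_j$ add up to $-k\dot c_j^2d\tau^2\equiv0$. By \eqref{trivial}, the terms containing the radii add up to
$$d(r_j+\varepsilon w_j)\,db_j\equiv d(\varepsilon w_j)\,d(w_j/\varepsilon)=dw_j^2-(\dot\varepsilon/\varepsilon)^2w_j^2\,d\tau^2\equiv dw_j^2.$$
Next apply \eqref{id1} to $(h^\circ_{ij},X_j)$. Now the terms containing $dc_j$ and $dr_j$ lie in $\II$ by \eqref{trivial}. Subtracting the two identities cancels the terms $Z(p_i)$ and leaves
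$$|dv|^2-|dF|^2\equiv\sum_j dw_j^2+\sum_i\langle dp_i,ds_i\rangle+\sum_{i,j}\big((dV^\circ_{ij})^2-|d\Gamma^\circ_{ij}|^2\big).$$

Drop the index $i$. We have $(ds)(Q_l)=dy_l-\alpha_l\,d\tau$ and $(ds)(\dot Q_l)=d\alpha_l-s(\ddot Q_l)\,d\tau$. Therefore
\begin{align*}
\langle dp,ds\rangle&=\sum_l\Big(dy_l\,(dy_l-\alpha_l\,d\tau)+y_l\,d\tau\,\big(d\alpha_l-s(\ddot Q_l)\,d\tau\big)\Big)\\
&\equiv\sum_l\big(dy_l^2-2\alpha_l\,dy_l\,d\tau\big).
\end{align*}
The term with $\kappa$ in \eqref{Si} and the difference $S_\beta-T_\beta$ also lie in $\II$. Hence $\Delta\in\II$. Subtracting $E(\tau,0)$ from $E$ only changes $q$ by a function of $\tau$.
\end{proof}

\subsection{Admissible solutions}

Since the entries of $\nu$ are independent over $\mathbb Q$, there is a continuous function $\mu:[1,\infty)\to(0,1]$ such that
$$|\nu\cdot\ell|\ge\mu(\omega)\sum_i|\nu_i|\qquad\text{for all }\ell\in\mathbb Z^k\setminus\{0\}\text{ with }\max_i|\ell_i|\le\omega.$$

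\begin{defi}\label{adm}
Let $\omega_j(\tau)\ge1$ be continuous functions, called frequencies. A solution is \emph{admissible} if $A$ is positive definite and the following conditions hold on $U$.
\begin{itemize}
\item[(A1)] The numbers $\Delta(\pa_\tau,\pa_\tau)$, $\Delta(\pa_\tau,e)$ and $\pa_\tau\big(\Delta(\pa_\tau,e)\big)$ are less than $\delta$ in absolute value, for every unit vector $e\in W$.
\item[(A2)] For each block, $\pi_\beta^*T_\beta(\pa_\tau,\pa_\tau)<1$. Moreover $|\sigma_\beta\circ\pi_\beta|$, $|\pa_\tau(\sigma_\beta\circ\pi_\beta)|$ and the norm of $d_y\sigma_\beta$ at $\pi_\beta(\tau,v)$ are less than $\delta$. The norm is dual to the vertical part of $T_\beta$.
\item[(A3)] The point $x_{ij}$ is interior to $J_j=[X_j-3\omega_j,X_j+3\omega_j]$. On $J_j$ we have $h_{ij}'>0$, and $\theta_{ij}=x+\arctan(h''_{ij}/h'_{ij})$ has positive derivative. Moreover
$$|\theta_{ij}(x_{ij})-X_j-\omega_jv_{ij}|<\mu(\omega_j).$$
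\end{itemize}
\end{defi}

\begin{lemma}\label{inj}
For an admissible solution, the maps $F$ and $\pi_\beta$ together separate the points of $U$.
\end{lemma}

\begin{proof}
Two points with the same images have the same $\tau$, $y$ and $w$, hence the same polynomials $h_{ij}$. Call them $(\tau,v)$ and $(\tau,\tilde v)$, and fix $j$. The argument of $\Gamma[h_{ij}]$ is $\theta_{ij}-\pi/2$. Hence $\theta_{ij}(x_{ij})-\theta_{ij}(\tilde x_{ij})=2\pi\ell_i$ with $\ell_i\in\mathbb Z$, and by (A3)
$$|2\pi\ell_i-\omega_j(v_{ij}-\tilde v_{ij})|<2\mu(\omega_j).$$
It follows that $|\ell_i|\le(4\omega_j+2)/2\pi\le\omega_j$. By \eqref{columns} it also follows that $\pi|\nu\cdot\ell|\le\mu(\omega_j)\sum|\nu_i|$. So $\ell=0$. Since $\theta_{ij}$ is increasing, $x_{ij}=\tilde x_{ij}$, and \eqref{system} gives $v_{ij}=\tilde v_{ij}$.
\end{proof}

\section{The smooth solution}

In this section $\varepsilon=0$ and $c_j=-r_jX_j$, so that $w_j=0$ and
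$$h_{ij}=r_j(x-X_j)+p_i.$$
We call $X_j$ the \emph{position} of the column $j$. For $\tau\le0$, and near every positive integer, the positions and frequencies will be constant, with $r_j=1/\omega_j$, $Q=0$ and $\kappa=0$. There the solution is $x_{ij}=X_j+\omega_jv_{ij}$, $y=0$, and $\Delta=0$.

Between consecutive nonnegative integers one column, the \emph{active} one, makes a \emph{move}. The polynomials $p_i$ will be almost constant on the interval $J_j$ of the active column and almost zero on the other intervals. In this way $p_i$ takes over the coordinate $v_{ij}$ from the active circle, which can then shrink and change its position and frequency at little cost.

\subsection{One move}

Denote the active index by $*$, and write $X,\omega,r$ for $X_*,\omega_*,r_*$. The other columns keep their positions, frequencies and radii. All positions lie in an interval $(0,B)$. The active column starts at distance $D_-$ from one end of it and stops at distance $D_+$ from the other end. We assume:
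\begin{itemize}
\item[(M)] $2\le D_\pm\le\sqrt B$, and every other column lies within $\sqrt{D_-}$ of the first end or within $\sqrt{D_+}$ of the second.
\end{itemize}
Put $D=\min(X,B-X)$ and $\eta=1/100$. To the ends $0$ and $B$ we attach the even polynomials
$$L_0=\Big(\frac xX\Big)^4\Big(\frac{x^2-B^2}{X^2-B^2}\Big)^8,\qquad
L_B=\Big(\frac xX\Big)^8\Big(\frac{x^2-B^2}{X^2-B^2}\Big)^4.$$
Except in stage 3 below, $L$ denotes the polynomial attached to the end nearer to $X$.

The move is driven by a function $u(\tau)\in(0,1]$ and has five stages of length $1/5$. In each stage we interpolate linearly between the stated values, using as parameter one fixed smooth monotone function which is constant near both ends of the stage.
\begin{enumerate}
\item $X$ is at rest and $u$ goes from $1$ to $D_-^{-\eta}$.
\item $u$ goes to $(B/2)^{-\eta}$, and $X$ moves to $B/2$ according to $D=u^{-1/\eta}$.
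\item $X$ and $u$ are at rest, $\omega$ goes to its new value, and $L$ goes from the polynomial of the first end to that of the second.
\item $u$ goes to $D_+^{-\eta}$, and $X$ moves towards the second end according to $D=u^{-1/\eta}$.
\item $X$ is at rest and $u$ returns to $1$.
\end{enumerate}
The remaining data are given by
\begin{equation}\label{data}
a=u^{-75}-1,\quad\chi=\frac1{1+2a^2},\quad r=\frac\chi\omega,\quad\kappa=\frac{\dot\chi}{2\chi},\quad R=2L-L^2,\quad Q=aR.
\end{equation}
Note that $\deg R\le 40$. We put $R_l=\Lambda^l\pa_x^{2l}R$.

\subsection{Estimates}

Let $f$ be a function of $\tau$ and of some bounded variables. We write $f=\OO(\phi)$ if every partial derivative of $f$ that involves $\pa_\tau$ exactly $\iota$ times is bounded by a constant times $\phi D^{\iota\eta}$. This includes $f$ itself. The constants may depend on the derivative, on $n$, on the time interval and on the frequencies. They may not depend on $B$, $D_\pm$ or the positions. We call $f$ \emph{negligible} if $f=\OO(D^{-1/8})$.

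Throughout the move $D^{-\eta}\le u\le1$, the derivatives of $u$ are bounded by absolute constants, and $\chi$ is comparable to $u^{150}$. In stages 2--4, $\chi$ is therefore comparable to $D^{-3/2}$. In stages 1 and 5, $X$ and $\omega$ are constant. This gives
\begin{equation}\label{scal}
\begin{gathered}
a=\OO(D^{3/4}),\qquad\chi^{-1}=\OO(D^{3/2}),\qquad \chi,\ a\chi=\OO(1),\qquad \dot a\chi,\ a\dot\chi=\OO(D^\eta),\\
\dot X=\OO(D^{1+\eta}),\qquad r\dot X,\ r\dot\omega=\OO(D^{-1/2+\eta}).
\end{gathered}
\end{equation}
Also $|\dot\chi|\le C_0$ for an absolute constant $C_0$, and $\dot r-\dot\chi/\omega$ is negligible.

\begin{lemma}\label{local}
Evaluate polynomials at $x=X_j+\omega_jz$, where $|z|\le3$. Then $R-1=\OO(D^{-2})$ for $j=*$, and $R=\OO(D^{-2})$ for $j\ne*$. For every $j$, the $x$-derivatives of $R$ of positive order are $\OO(D^{-2})$, and $\dot R_l=\OO(D^{-1+\eta})$.
\end{lemma}

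\begin{proof}
Let $j=*$. Each of $L_0,L_B$ is a product of factors $1+(x-X)/(X-\xi)$ with $\xi\in\{0,\pm B\}$, and $1/(X-\xi)=\OO(D^{-1})$. Hence $1-L$ and all its $x$-derivatives are $\OO(D^{-1})$. The claims about $R$ follow from $1-R=(1-L)^2$.

Let $j\ne*$. Denote by $\xi$ the end nearer to $X$ and by $\xi'$ the other one; in stage 3 we use both choices. Up to a power of $(x+B)/(X+B)$, which is $\OO(1)$, the polynomial $L_\xi$ is
$$\Big(\frac{x-\xi}{X-\xi}\Big)^4\Big(\frac{x-\xi'}{X-\xi'}\Big)^8,\qquad |X-\xi|=D,\quad|X-\xi'|\ge B/2.$$
By (M), either $|X_j-\xi|\le\sqrt D$ or $|X_j-\xi'|\le\sqrt B$. In the first case the two factors are $\OO(D^{-2})$ and $\OO(1)$. In the second case they are $\OO(B^4D^{-4})$ and $\OO(B^{-4})$. The same bounds hold for their $x$-derivatives. So $L$, $R$ and their $x$-derivatives are $\OO(D^{-2})$.

Finally, $\dot R_l$ is a derivative at fixed $x$. It equals the derivative at fixed $z$ minus $(\dot X_j+\dot\omega_jz)R_l'$, so \eqref{scal} gives the last claim.
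\end{proof}

\begin{proposition}\label{move}
There is a constant $C_1=C_1(n)$ with the following property. Suppose that $\omega_j^2\ge C_1/\delta$ for all $j$ throughout the move, and that (M) holds. If $D_\pm$ exceed a threshold which depends only on $n$, the time interval and the frequencies, then \eqref{system} has an admissible solution during the move. Near both ends of the move it is $x_{ij}=X_j+\omega_jv_{ij}$, $y=0$.
\end{proposition}

\begin{proof}
Since $\varepsilon=0$, the rows are independent and the columns satisfy (A2) trivially. Fix a row and drop the index $i$.

\emph{Existence.} We look for a solution of the form
$$x_j=X_j+\omega_jz_j,\qquad y_l=2a\chi Y_l,\qquad|z_j|,|Y_l|\le3.$$
Then $p=(1-\chi)\sum Y_lR_l$. The second equation of \eqref{system} follows from
\begin{equation}\label{Yeq}
s(R_l)=2\chi Y_l,\qquad\text{that is,}\qquad Y_l=\chi^{-1}\sum_j\int_0^{z_j}R_l\,\pa_zP[h_j]\,dz.
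\end{equation}
By Lemma \ref{local}, $\pa_zP[h_j]$ is $\chi+\OO(D^{-2})$ for $j=*$ and $1+\OO(D^{-2})$ otherwise. Recall that $\chi^{-1}=\OO(D^{3/2})$. Up to terms $\OO(D^{-1/2})$, the first equation of \eqref{system} and \eqref{Yeq} therefore read
$$z_j=v_j\ \ (j\ne*),\qquad\chi z_*+(1-\chi)Y_0=v_*,\qquad Y_0=z_*,\qquad Y_l=0\ \ (l\ge1).$$
This linear system has determinant $\pm1$ and an inverse which is $\OO(1)$. For large $D$ the contraction principle gives a unique solution, with invertible Jacobian. Differentiating the equations repeatedly shows that
\begin{equation}\label{sol}
z_j=v_j+\OO(D^{-1/2}),\qquad Y_0=v_*+\OO(D^{-1/2}),\qquad Y_l=\OO(D^{-1/2})\ \ (l\ge1).
\end{equation}
Where $a>0$, our system differs from \eqref{system} only by shifts and nonzero scalings. Where $a=0$, \eqref{system} reduces to $x_j=X_j+\omega_jv_j$, $y=0$. So the Jacobian of \eqref{system} is invertible in both cases.

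\emph{Condition (A3).} On $J_j$ we have $h_j'=r_j+\OO(D^{-2})$ and $h_j'',h_j'''=\OO(D^{-2})$, while $1/r_j=\OO(D^{3/2})$. Hence $\theta_j-x$ and $\theta_j'-1$ are $\OO(D^{-1/2})$. Together with \eqref{sol}, this gives (A3) for large $D$.

\emph{The curves.} Write $F_j=-\ii e^{\ii x_j}G_j$, where $G_j=(h_j'+\ii h_j'')(x_j)=r_j+\OO(D^{-2})$. Then $|dF_j|^2=|dG_j+\ii G_j\,dx_j|^2$. By \eqref{scal} and \eqref{sol},
$$\pa_\tau G_j+\ii G_j\pa_\tau x_j=\dot r_j+\OO(D^{-1/2+\eta}),\qquad
\pa_eG_j+\ii G_j\pa_ex_j=\ii r_j\pa_ex_j+\OO(D^{-2}).$$
The first main term is real and the second is imaginary. Consequently
\begin{equation}\label{Fest}
\langle\pa_\tau F_j,\pa_eF_j\rangle\quad\text{and}\quad|\pa_\tau F_j|^2-\dot r_j^2\quad\text{are negligible}.
\end{equation}

\emph{The form $T_\beta$.} On the base we have $V_j^\circ=a\sum_ly_l(R_l+R_l'')(X_j)$. By Lemma \ref{local}, the forms $d_yV^\circ_*-a\,dy_0$ and $e^{-\ii X_j}d_y\Gamma^\circ_j$ are combinations of the $dy_l$ with coefficients $\OO(D^{-5/4})$. In particular, for large $D$,
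\begin{equation}\label{Apos}
A\ge\tfrac12\sum_ldy_l^2+\sum_j(d_yV^\circ_j)^2.
\end{equation}
Let $\zeta$ be the vertical part of $S_\beta(\pi_{\beta*}\pa_\tau,\cdot)$. With $\pa_\tau$ acting on functions on $U$,
$$\zeta=\sum_l(\pa_\tau y_l-\alpha_l)\,dy_l-\kappa y_0\,dy_0+\sum_j\Big(\pa_\tau V_j^\circ\,d_yV_j^\circ-\mathrm{Re}\big(\overline{\pa_\tau\Gamma^\circ_j}\,d_y\Gamma^\circ_j\big)\Big).$$
By \eqref{Yeq} we have $\alpha_l=2\dot a\chi Y_l+a\,s(\dot R_l)$, and $a\,s(\dot R_l)=\OO(D^{-1/4+\eta})$ by Lemma \ref{local}. Using \eqref{scal} and \eqref{sol} we find
\begin{align*}
\pa_\tau y_0-\alpha_0&=2a\dot\chi v_*+\OO(D^{-1/4+\eta}),&
\pa_\tau y_l-\alpha_l&=\OO(D^{-1/4+\eta})\quad(l\ge1),\\
\pa_\tau V^\circ_*&=-\dot\chi v_*+\OO(D^{-1/2+\eta}),&
\pa_\tau V^\circ_j&=\OO(D^{-2+\eta})\quad(j\ne*),\\
\kappa y_0&=a\dot\chi v_*+\OO(D^{-1/2+\eta}),&
e^{-\ii X_j}\pa_\tau\Gamma^\circ_j&=\OO(D^\eta).
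\end{align*}
The main terms of $\zeta$ are $2a\dot\chi v_*\,dy_0-a\dot\chi v_*\,dy_0-\dot\chi v_*\,d_yV^\circ_*$. Their sum is $-\dot\chi v_*(d_yV^\circ_*-a\,dy_0)$. Hence $\zeta$ is a combination of the forms $dy_l$ and $d_yV^\circ_j$ with negligible coefficients.

By \eqref{Ti} and \eqref{Apos}, $\pi_\beta^*T_\beta(\pa_\tau,\pa_\tau)=A^{-1}(\zeta,\zeta)$ is at most a constant times $D^{-1/4}$. Since $\pa_ey_l$ and $\pa_eV^\circ_j$ are $\OO(1)$, the function $\pi_\beta^*T_\beta(\pa_\tau,e)=\zeta(\pi_{\beta*}e)$ is negligible.

\emph{Conditions (A1) and (A2).} Sum over the rows and use \eqref{Fest}. We see that $\Delta(\pa_\tau,e)$ is negligible, so it tends to zero together with its $\tau$-derivative as $D\to\infty$. We also get $|\Delta(\pa_\tau,\pa_\tau)|\le kC_0^2/\omega^2+o(1)$.

Next, $|y_0|\le3$, and $y_l=\OO(D^{-1/2})$ for $l\ge1$. Up to negligible terms and coefficients we therefore have
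$$\sigma_\beta\circ\pi_\beta=\sum_jr_j^2,\qquad\pa_\tau(\sigma_\beta\circ\pi_\beta)=2\chi\dot\chi/\omega^2,\qquad d_y\sigma_\beta=\Lambda^{-1}y_0\,dy_1.$$
By \eqref{Apos} the last form has norm at most $3\sqrt2/\Lambda<\delta/2$. With $C_1=2(kC_0^2+2C_0+m)$, all the other main terms are at most $\delta/2$ as well. Since $D\ge\min(D_-,D_+)$, the Proposition follows.
\end{proof}

\subsection{The sequence of moves}

It remains to arrange the moves so that (M) always holds. We group them in \emph{rounds} of $2m$ moves. In every round the active columns are, in order,
$$m,\ m-1,\ \dots,\ 1,\ 1,\ \dots,\ m-1,\ m.$$
We choose the frequencies first. Every column is active at least once in any $2m$ consecutive moves. Hence its initial frequency, and its new frequency at each move, can be taken so large that $\omega_j^2\ge C_1/\delta$ for all $\tau\ge-1$. This fixes the threshold of Proposition \ref{move} for every move.

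For the round $\rho=0,1,\dots$ choose a number $D^\rho_1\ge2$ which exceeds the thresholds of all moves in the rounds $\rho-1$ and $\rho$. Put
$$D^\rho_{j+1}=(D^\rho_j)^2,\qquad B^\rho=\max(D^\rho_m,D^{\rho+1}_m)^2.$$
At the beginning of the round the column $j$ is at $D^\rho_j$. Its first move takes it to $B^\rho-D^\rho_{m+1-j}$, and its second move takes it to $D^{\rho+1}_j$.

In each move the active column is the farthest from its end among the columns that it leaves, and also among those that it joins. Successive distances are squares of one another, so (M) holds with $B=B^\rho$. On $[-1,0]$ the conditions of Definition \ref{adm} are immediate. Together with Proposition \ref{move}, this proves the following result.

\begin{theorem}\label{smooth}
There are smooth data and frequencies for which \eqref{system} has an admissible solution on $U$.
\end{theorem}

\section{The analytic solution}

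The data of Theorem \ref{smooth} are not regular, so Theorem \ref{split} does not apply to them. On the other hand, they are subject to no differential equation and can be perturbed freely.

\begin{theorem}\label{analytic}
There are regular data for which \eqref{system} has an admissible solution on $U$.
\end{theorem}

\begin{proof}
Write \eqref{system} as $\Psi(\tau,v,\xi)=0$, with $\xi=(x,y,w)$. Let $\xi^0$ be the solution of Theorem \ref{smooth} and let $J=\pa_\xi\Psi(\tau,v,\xi^0)$. Since $v$ ranges over a compact set, there is a positive continuous function $\varrho(\tau)$ such that $\|1-J^{-1}\pa_\xi\Psi\|<1/4$ for $|\xi-\xi^0|\le\varrho$.

Perturb the data and their first three derivatives by less than a positive continuous function $\epsilon(\tau)$, and call the new system $\tilde\Psi=0$. If $\epsilon$ is small enough, then
$$\|1-J^{-1}\pa_\xi\tilde\Psi\|<\tfrac12\quad\text{for }|\xi-\xi^0|\le\varrho,\qquad|J^{-1}\tilde\Psi(\tau,v,\xi^0)|<\tfrac12\varrho.$$
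So $\tilde\Psi$ has exactly one zero in this ball, and that zero is interior. By the implicit function theorem these zeros form a solution on $U$.

The $2$-jet of this solution at $(\tau,v)$ depends continuously on the $2$-jet of the data at $\tau$. The definitions of $\alpha_{il}$, $T_\beta$, $\sigma_\beta$ and $\Delta$ involve no inverse other than that of $A$. Hence all the quantities in Definition \ref{adm} depend continuously on the $3$-jet of the data at $\tau$. The inequalities are strict, and on each compact interval of $\tau$ their variables range over a compact set. They therefore persist, with the same frequencies, if $\epsilon$ is small enough.

We make such a perturbation in two steps. First we replace $\varepsilon$ and the coefficient of $x^{42}$ in $Q$, which were zero, by very small positive smooth functions. Then we apply Theorem \ref{Wh} to all the data, closely enough to keep these two functions positive.
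\end{proof}

\section{Analytic embeddings of $\HH^n$}

We can now combine Theorems \ref{split} and \ref{analytic}.

\begin{theorem}\label{mainth}
There is an absolute constant $C$ such that, for every $n\ge2$, the hyperbolic space $\HH^n$ has a proper real analytic isometric embedding into a Euclidean space of dimension at most $2n+C\sqrt n$.
\end{theorem}

\begin{proof}
Take the solution of Theorem \ref{analytic}, and let $E$, $q$, $q_\beta$ be as in \eqref{splitting}.

\emph{The height function.} We have $\pa_eE=2\Delta(\pa_\tau,e)$, $E(\tau,0)=0$ and $q=\Delta(\pa_\tau,\pa_\tau)-\pa_\tau E$. So (A1) gives
$$|E|\le4\delta,\qquad|\pa_\tau E|\le4\delta,\qquad|q|\le5\delta.$$
Define
$$t=\tau-e^{2\tau}E(\tau,v).$$
Then $|t-\tau|\le4\delta_0$ and $\pa_\tau t\ge1-12\delta_0$. Thus $(t,v)$ are analytic coordinates on $U$, and the interior of $U$ contains the set $\{t\ge0,\ |v|\le1\}$. The metric
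$$g=dt^2+e^{2t}|dv|^2$$
is that of the upper half-space model of $\HH^{n+1}$, with height $e^{-t}$. The hemisphere
$$H=\{|v|^2+e^{-2t}=1\}\subset U$$
is isometric to $\HH^n$, and $t$ is a proper function on it. It suffices to find an injective analytic isometric immersion of $(U,g)$ having $t/4$ as a coordinate.

\emph{Splitting the metric.} With $\sigma=|F|^2$ we have $|d(e^tF)|^2=e^{2t}(|dF|^2+dt\,d\sigma+\sigma\,dt^2)$. Use \eqref{splitting} and $E=e^{-2\tau}(\tau-t)$. Omitting pull-backs from the notation, we obtain
\begin{equation}\label{decomp}
g=|d(e^tF)|^2+\tfrac1{16}dt^2+g_0+\sum_\beta g_\beta,
\end{equation}
where
\begin{align*}
g_0&=\tfrac78dt^2-\tfrac1{16}d\tau^2+e^{2(t-\tau)}\big((1+2t-2\tau)\,d\tau^2-d\tau\,dt\big)+e^{2t}q\,d\tau^2,\\
g_\beta&=e^{2t}\big(T_\beta-dt\,d\sigma_\beta-\sigma_\beta\,dt^2\big)+\tfrac1{16K}(dt^2+d\tau^2).
\end{align*}
On $U$ we have $e^{2t}\delta\le2\delta_0$. The coefficients of $g_0$ therefore differ by less than $1/20$ from those of $\frac78dt^2-d\tau\,dt+\frac{15}{16}d\tau^2$. So $g_0$ is a positive definite form in $dt$ and $d\tau$.

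The tensor $g_\beta$ is analytic on the product of the $t$-line with the base of $\beta$. We claim that it is positive definite at the points of the image of $U$. Write a tangent vector there as
$$\lambda_1\pa_t+\xi,\qquad\xi=\lambda_2\,\pi_{\beta*}\pa_\tau+\phi,$$
with $\phi$ vertical, and put $\|\xi\|^2=T_\beta(\xi,\xi)$. By (A2), $\|\phi\|\le\|\xi\|+|\lambda_2|$, and hence $|d\sigma_\beta(\xi)|\le\delta(2|\lambda_2|+\|\xi\|)$. It follows that the value of $g_\beta$ on this vector is at least
$$\tfrac12e^{2t}\|\xi\|^2+\Big(\tfrac1{16K}-3e^{2t}\delta\Big)(\lambda_1^2+\lambda_2^2).$$
The second coefficient is positive, and $T_\beta$ is definite on vertical vectors. This proves the claim.

\emph{The function $q$.} The form $g_0$ still depends on all the blocks through $q$, so we make $q$ into a coordinate. The image of $U$ in each base is compact over compact intervals of $\tau$. By Theorem \ref{Wh} there is an analytic function $\gamma(\tau)>0$, with $\gamma$ and $\dot\gamma$ so small that the forms
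$$\tilde g_\beta=g_\beta-K\big(d(\gamma q_\beta)\big)^2$$
remain positive definite on the images of $U$. Put $f_\beta=\sqrt K\,\gamma\,(q_\beta-q/K)$. Since $q=\sum q_\beta$,
$$K\sum_\beta\big(d(\gamma q_\beta)\big)^2=\big(d(\gamma q)\big)^2+\sum_\beta df_\beta^2.$$
The form $\tilde g_0=g_0+(d(\gamma q))^2$ is an analytic tensor in the three variables $(t,\tau,\gamma q)$, and it is positive definite on the image of $U$. Now \eqref{decomp} becomes
\begin{equation}\label{final}
g=|d(e^tF)|^2+\tfrac1{16}dt^2+\sum_\beta df_\beta^2+\tilde g_0+\sum_\beta\tilde g_\beta.
\end{equation}

\emph{The embedding.} Each of $\tilde g_0$, $\tilde g_\beta$ is an analytic Riemannian metric on a connected open neighbourhood of the image of $U$. This neighbourhood has dimension $24$ for a row, and dimension $3$ for a column and for $\tilde g_0$. Let $\Phi_0$ and $\Phi_\beta$ be the embeddings given by Theorem \ref{NG}. By \eqref{final},
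$$\Phi=\Big(e^tF,\ \ t/4,\ \ (f_\beta)_\beta,\ \ \Phi_0(t,\tau,\gamma q),\ \ \big(\Phi_\beta(t,\pi_\beta)\big)_\beta\Big)$$
is an analytic isometric immersion of $(U,g)$. Its value determines $t$, $F$ and all the $\pi_\beta$, so it is injective by Lemma \ref{inj}. Its restriction to $H$ is a proper injective immersion, hence an embedding.

The target has dimension
$$2km+1+K+(m+1)N(3)+kN(24).$$
Since $km\le n+3m$, $m\le\sqrt n+1$ and $k\le\sqrt n+3$, this is at most $2n+C\sqrt n$.
\end{proof}

Together with Cartan's lower bound, Theorem \ref{mainth} gives \eqref{result}.

\section{Conclusions}

We have determined the least dimension of a proper real analytic isometric embedding of $\HH^n$ to leading order. Asymptotically it coincides with the dimension $2n-1$ that is already needed for a small open set. The proof rests on two properties of the involutes of a circle. Both their metric \eqref{id1} and their distance from the origin \eqref{id2} are expressed through the same finite set of integrals. Moreover, polynomials of bounded degree are enough to single out one of many intervals, provided the intervals are suitably spaced.

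Two questions remain open.

\medskip
\emph{The size of the error term.} Each row pays for the auxiliary coordinates that its directions share, and each column pays for remembering its own radius and position. The product of the numbers of rows and columns is at least $n$, so the present scheme cannot give less than $O(\sqrt n)$. We do not know whether $e(n)-2n$ is bounded above. Gromov's conjecture $e(n)\le2n$ remains open for every $n\ge3$.

\medskip
\emph{The extrinsic curvature.} The smooth immersion of \cite[Theorem B]{Gu} has bounded second fundamental form. Our circles become extremely small during a move, and Theorem \ref{NG} is applied without any estimate, so the construction gives no such bound. It would be interesting to know whether $\HH^n$ has an analytic isometric embedding with bounded second fundamental form in dimension $(2+o(1))n$.

\end{document}
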